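\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[top=1in, bottom=1in, left=1.2in, right=1.2in]{geometry}
\usepackage{mathrsfs}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sX}{\mathscr{X}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\Ob}{\overline{O}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\mb}{\overline{\mathfrak{m}}}
\newcommand{\perfd}{\mathrm{perfd}}
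\newcommand{\ppt}{\operatorname{ppt}}
\newcommand{\fpt}{\operatorname{fpt}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Inv}{\operatorname{Inv}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\down}[1]{\lfloor #1 \rfloor}
\newcommand{\dtf}[1]{{\slshape #1}}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{MainThm}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\begin{document}
\title[ACC for perfectoid pure thresholds]{The ascending chain condition and $\m$-adic determinacy for perfectoid pure thresholds}
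\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the mixed characteristic form of the ACC conjecture for $F$-pure thresholds. For a fixed prime $p$, the perfectoid pure thresholds of ideals in complete intersections of bounded dimension and residue characteristic $p$ satisfy the ascending chain condition. This includes the plus-pure thresholds in regular local rings of arbitrary ramification. We also show that whether the threshold is at least a given rational number $c$ depends only on the ring and the ideal modulo $\m^N$, where $N$ depends only on $c$, $p$, and the dimension.
\end{abstract}

\maketitle

\section{Introduction}

The singularities of a hypersurface, or of an ideal, are measured in characteristic zero by the log canonical threshold, and in characteristic $p$ by the $F$-pure threshold \cite{TW04}. These invariants have a counterpart in mixed characteristic. If $(R,\m)$ is a complete regular local ring with absolute integral closure $R^+$, the \emph{plus-pure threshold} of $f \in \m$ is $\sup\set{t \in \QQ_{\geq 0} : f^t \notin \m R^+}$ \cite{CPQST}. Allowing arbitrary perfectoid algebras in place of $R^+$ gives the \emph{perfectoid pure threshold} $\ppt(R,\fa)$, which is defined for every proper ideal $\fa$ of a perfectoid pure ring \cite{BMP24, Yos25a, CFM26}. It equals the plus-pure threshold when $R$ is regular, and the $F$-pure threshold when $R$ has characteristic $p$.

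A central property of such thresholds is the ascending chain condition (ACC). For log canonical thresholds, it was proved on smooth varieties and on local complete intersections in \cite{dFEM10}, and in general in \cite{HMX14}. For $F$-pure thresholds, it was conjectured by Blickle, Musta\c{t}\u{a}, and Smith \cite[Conjecture 4.4]{BMS09}, and proved by Sato for regular rings and for normal complete intersections \cite{Sat19, Sat21}. This leaves the arithmetic case.

\begin{question}\label{Q1}
Do the perfectoid pure thresholds in regular local rings, or in complete intersections, of fixed dimension and residue characteristic satisfy the ACC?
\end{question}

It was observed in \cite[Remark 4.5]{BMS09} that the ACC prevents a threshold from dropping under small $\m$-adic perturbations. Hern\'andez, N\'u\~nez-Betancourt, and Witt formulated this consequence as \cite[Conjecture 1.2]{HNW18}, and proved that the $F$-pure threshold of a polynomial with an isolated singularity is even locally constant. Their conjecture follows from Sato's theorem, and it too makes sense in mixed characteristic.

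\begin{question}\label{Q2}
Given $f \in \m$, is there an integer $N$ such that $\ppt(R,f+h) \geq \ppt(R,f)$ for all $h \in \m^N$?
\end{question}

The earlier results on Question \ref{Q1} that we know of concern the single element $f=p$. Yoshikawa identified the numbers $\ppt(R,p)$, for $R$ regular, with $F$-pure thresholds, so that Sato's theorem applies to them \cite[Theorem C]{Yos25b}. Takamatsu and Yoshikawa proved the ACC for $\ppt(R,p)$ when $R$ runs over the Witt vector lifts of rational double points \cite{TY26}. For other elements, even the thresholds of simple equations such as $p^a+x^b$ are delicate \cite{CPQST, BJP25}. The difficulty is that the arguments in characteristic $p$ iterate Frobenius on a Noetherian ring. In mixed characteristic, Frobenius becomes available only after tilting, and the tilt is far from Noetherian and changes with $f$.

Our main results answer both questions affirmatively, for all ideals and with no hypothesis on the singular locus or on ramification.

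\begin{MainThm}[cf.\ Theorems \ref{ThmACC} and \ref{ThmDet}, and Corollary \ref{CorSC}]
Fix a prime $p$ and an integer $n \geq 1$. Let $\mathscr{C}_{n,p}$ be the class of pairs $(R,\fa)$, where $(R,\m)$ is a complete local ring of dimension at most $n$ and residue characteristic $p$ that is a perfectoid pure complete intersection, and $\fa \subseteq \m$ is an ideal.
\begin{enumerate}
\item The set $\set{\ppt(R,\fa) : (R,\fa) \in \mathscr{C}_{n,p}}$ satisfies the ACC, and its closure in $\RR$ is contained in $\QQ$.
\item For every rational $c>0$, there is an integer $N=N(n,p,c)$ such that, for $(R,\fa) \in \mathscr{C}_{n,p}$, whether $\ppt(R,\fa) \geq c$ depends only on the isomorphism class of the pair $(R/\m^N, (\fa+\m^N)/\m^N)$.
\item In particular, $\ppt(R,f+h) \geq \ppt(R,f)$ for all $h \in \m^N$, where $N$ depends only on $n$, $p$, and $\ppt(R,f)$.
\end{enumerate}
\end{MainThm}

\begin{remark}
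The rings compared in (2) need not have the same characteristic, so (2) relates plus-pure thresholds in highly ramified rings to $F$-pure thresholds (Corollary \ref{CorRam}). In contrast with the bounds in \cite{HNW18}, the integer $N$ comes from a compactness argument and is not explicit.
\end{remark}

The proof has two parts. In Section \ref{S:fin}, we adjoin $p$-power roots of the equations, tilt, and study top local cohomology. This module is huge, but the classes that compute thresholds are eigenvectors for a Galois group, and we show that the relevant invariant classes form an Artinian module (Theorem \ref{ThmFin}). The local computations behind this follow Tate, Faltings, and Scholze \cite{Tat67, Fal88, Sch13}. In Section \ref{S:main}, we use this finiteness to show that the inequality $\ppt \geq c$, which a priori involves infinitely many iterates of Frobenius, is witnessed by a finite amount of linear algebra in a prismatic envelope. The opposite inequality also has a finite witness, and compactness of the space of all equations does the rest. In characteristic $p$, the ACC is Sato's theorem, which we do not use.

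\begin{notation}
Throughout, $p$ is a fixed prime, and $\DD$ is the set of non-negative elements of $\ZZ[1/p]$. For $u \in \RR^r$, we set $|u| = u_1+\cdots+u_r$. By \dtf{roots} of an element we mean a compatible system of $p$-power roots. Given roots of $f_1,\ldots,f_r$ and $u \in \DD^r$, we write $f^u = f_1^{u_1}\cdots f_r^{u_r}$. The notation $P[f^{1/p^\infty}]$ means that roots are adjoined formally. The letter $s$ always denotes an element of $\DD \cap [0,1)$. Cohomology of profinite groups is continuous cohomology of discrete modules.
\end{notation}

\section{Preliminaries}

\subsection{Perfectoid rings}

We use perfectoid rings in the sense of \cite{BMS18}, and begin by stating the results about them that we need.

\begin{remark}\label{facts}
Let $P$ be a perfectoid ring.
\begin{enumerate}
\item \label{f:ops} $P$ is reduced. Perfectoid rings are stable under $p$-completed tensor products, $p$-completed filtered colimits, $p$-completed quotients by systems of roots, and completion along finitely generated ideals containing $p$ \cite[\S 2.1]{CS24}. A $p$-complete, $p$-torsion-free $\ZZ_p[p^{1/p^\infty}]$-algebra $P'$ is perfectoid if Frobenius $P'/p^{1/p} \to P'/p$ is bijective \cite[Lemma 3.10]{BMS18}.
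\item \label{f:perfd} An integral $P$-algebra $P'$ has a universal perfectoid algebra $P'_\perfd$. If $P'$ is a quotient of a perfectoid ring, then $P' \to P'_\perfd$ is surjective \cite[Theorems 7.4 and 10.11]{BS22}. We use the same notation for rings that are of this kind after $p$-completion.
\item \label{f:andre} (Andr\'e's flatness lemma.) For $f \in P$, the map $P \to P[f^{1/p^\infty}]_\perfd$ is $p$-completely faithfully flat. Moreover, $P$ has a $p$-completely faithfully flat perfectoid extension that is absolutely integrally closed \cite{And18}, \cite[Theorem 7.14 and its proof]{BS22}.
\item \label{f:purity} (Almost purity.) Let $b \in P$, and let $\mathfrak{j}$ be the kernel of $P \to (P/b)_\perfd$, an ideal that is idempotent modulo each power of $p$. Let $P'$ be the perfectoidization of a finite free $P$-algebra with an action of a finite group $\Gamma$ that makes it a Galois cover away from $V(b)$. Then, modulo each power of $p$, the maps $P \to R\Gamma(\Gamma,P')$ and $P' \otimes_P P' \to \prod_\Gamma P'$ are isomorphisms up to modules killed by $\mathfrak{j}$ \cite[Theorem 10.9]{BS22}.
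\item \label{f:BS} (Brian\c{c}on--Skoda.) If $J \subseteq P$ is generated by $r$ elements, then the integral closure of $J^{r+l}$ lies in $J^l$ for all $l \geq 1$ \cite[Corollary 3.20]{MMRS25}.
\item \label{f:dds} (Derived direct summand theorem.) If $R$ is a regular ring and $Y \to \Spec R$ is proper and surjective, then $R \to R\Gamma(Y,\mathcal{O}_Y)$ splits \cite{And18, Bha18}.
\end{enumerate}
\end{remark}

\begin{lemma}\label{descent}
In the setting of Remark \ref{facts} \eqref{f:purity}, let $M$ be a $p$-power torsion $P$-module. Let $U \subseteq M \otimes_P P'$ be a $\Gamma$-stable $P'$-submodule that meets the image of $M$ only in zero. Then, for every perfectoid $P'$-algebra $P''$, the image of $U$ in $M \otimes_P P''$ is killed by $\sqrt{bP''}$.
\end{lemma}

\begin{proof}
Let $\xi \in U$ be killed by $p^l$, and let $e \in \mathfrak{j}$. There are $a_i,b_i \in P'$ such that, modulo $p^l$, the sum $\sum_i a_i \gamma(b_i)$ equals $e$ for $\gamma=1$ and $0$ for $\gamma \neq 1$. Thus $e\xi = \sum_i a_i \xi_i$, where $\xi_i = \sum_\gamma \gamma(b_i\xi)$. Each $\xi_i$ lies in $U$ and in the image of $M \otimes_P (P')^\Gamma$. Hence $\mathfrak{j}\xi_i$ lies in the image of $M$, and is zero. By idempotence, $\mathfrak{j}\xi=0$. Finally, the $p$-completion of $P''/\mathfrak{j}P''$ is perfectoid, hence reduced, so $\sqrt{bP''} \subseteq \mathfrak{j}P''+p^lP''$.
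\end{proof}

\subsection{Perfectoid pure thresholds}

Let $(R,\m)$ be a complete local complete intersection of dimension $d$ and residue characteristic $p$, and let $\eta_R$ generate the socle of $H^d_\m(R)$. If $P$ is an $R$-algebra and $b \in P$, then the linear map $R \to P$ with $1 \mapsto b$ is pure if and only if $b\eta_R \neq 0$ in $H^d_\m(P) = H^d_\m(R) \otimes_R P$. This condition is unchanged by $p$-completely faithfully flat extensions of $P$, and by $\m$-adic completion.

\begin{definition}\cite{BMP24, Yos25a, CFM26}
The ring $R$ is \dtf{perfectoid pure} if $\eta_R \neq 0$ in $H^d_\m(P)$ for some perfectoid $R$-algebra $P$. In this case, the \dtf{perfectoid pure threshold} $\ppt(R,\fa)$ of $\fa = (f_1,\ldots,f_r) \subseteq \m$ is the supremum of $|u|$ over all $u \in \DD^r$ such that $f^u\eta_R \neq 0$ in $H^d_\m(P)$ for some perfectoid $R$-algebra $P$ with roots of the $f_i$.
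\end{definition}

\begin{remark}\label{generators}
The threshold depends only on the integral closure of $\fa$, and in particular not on the generators. Indeed, let $f_0$ be integral over $\fa$, and set $J=(f_1^{1/q},\ldots,f_r^{1/q})P$ for a large power $q$ of $p$. A monomial of degree $t$ in $f_0,\ldots,f_r$ is integral over $J^{tq}$. By Remark \ref{facts} \eqref{f:BS}, it is a combination of monomials of degree $t-r/q$ in $f_1,\ldots,f_r$.
\end{remark}

The reductions in the rest of this subsection are close to results in \cite{BMP24, CFM26}. We include proofs of the forms that we use.

\begin{lemma}\label{residue}
Write $R = C[[x_1,\ldots,x_m]]/I$, where $C$ is a Cohen ring of the residue field $\kappa$, and let $k$ be an algebraic closure of $\kappa$. Map $C$ to $W(k)$ by sending lifts of a $p$-basis to Teichm\"uller representatives, and set $R' = W(k)[[x_1,\ldots,x_m]]/(I)$. If $R$ is perfectoid pure, then so is $R'$, and $\ppt(R,\fa) = \ppt(R',\fa R')$.
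\end{lemma}

\begin{proof}
We may take $\eta_{R'}$ to be the image of $\eta_R$, and every perfectoid $R'$-algebra is an $R$-algebra. Conversely, let $P$ be a perfectoid $R$-algebra. After adjoining roots of $p$ and of the lifts of the $p$-basis, $P$ is an algebra over $W(\kappa^{1/p^\infty})$. Extend scalars to $W(k)$ and complete $\m$-adically. The result is a perfectoid $R'$-algebra, and no step affects the vanishing of $f^u\eta_R$.
\end{proof}

The next comparison was anticipated in \cite[\S 2.1]{CPQST}.

\begin{proposition}\label{plus}
If $R$ is regular of mixed characteristic and $0 \neq f \in \m$, then $\ppt(R,f)$ is the plus-pure threshold of $f$.
\end{proposition}

\begin{proof}
By \cite[\S 2.1]{CPQST}, the plus-pure threshold is the supremum of the $t$ with $f^t\eta_R \neq 0$ in $H^d_\m(R^+)$. It is at most $\ppt(R,f)$, because the $p$-completion of $R^+$ is perfectoid. It cannot increase on passing to the ring $R'$ of Lemma \ref{residue}, so for the reverse inequality we may assume that the residue field is algebraically closed.

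Adjoin roots of a regular system of parameters to $R$, and let $R_\infty$ be the $p$-completion. This ring is perfectoid \cite[Lemma 5.2]{Ces19}, and $H^d_\m(R_\infty)$ injects into $H^d_\m(R^+)$ by Remark \ref{facts} \eqref{f:dds}. Suppose that $f^{a/N}\eta_R=0$ in $H^d_\m(R^+)$, where $p \nmid N$. Then Lemma \ref{descent} applies to $P'=R_\infty[f^{1/N}]_\perfd$, $b=f$, and $U=P'f^{a/N}\eta_R$.

Now let $P$ be a perfectoid $R$-algebra with roots of $f$, and let $t \in \DD$ exceed $a/N$. We may assume that $P$ is absolutely integrally closed, and hence a $P'$-algebra. By Lemma \ref{descent}, the element $e=f^{a/N}f^\delta$ kills $\eta_R$ in $H^d_\m(P)$ for every positive $\delta \in \DD$. For $\delta$ small and $l$ large, $f^t$ is integral over $(e^{1/l})^{l+1}$, so $f^t \in eP$ by Remark \ref{facts} \eqref{f:BS}. Thus $f^t\eta_R=0$.
\end{proof}

\begin{notation}\label{setup}
Let $k$ be an algebraically closed field of characteristic $p$, and set $W=W(k)$. Let $\Kb$ be an algebraic closure of $W[1/p]$, with ring of integers $(\Ob,\mb)$, and fix roots of $p$ in $\Ob$. Set $A=W[[x_1,\ldots,x_m]]$, with maximal ideal $\n$. Consider a list
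\[ h=(h_1,\ldots,h_\ell) = (f_1,\ldots,f_r,g_1,\ldots,g_{\ell-r}) \]
of elements of $\n$, with $r \geq 1$, and set $g = \prod_j g_j$. The $p$-completion $A_\infty$ of $(A \otimes_W \Ob)[x^{1/p^\infty}]$ is perfectoid, and we set $B = A_\infty[h^{1/p^\infty}]_\perfd$. This ring is $p$-completely faithfully flat over $A$, and hence flat \cite[Lemma 5.15]{Bha20}. With the convention $\sup\emptyset = 0$, define
\[ \lambda(h) = \sup\set{ |u| : u \in \DD^r, \ g^s f^u \eta_A \neq 0 \text{ in } H^{m+1}_\n(B) \text{ for all } s}. \]
\end{notation}

\begin{lemma}\label{adjunction}
Suppose that the $g_j$ form a regular sequence and that $R=A/(g_1,\ldots,g_{\ell-r})$ is perfectoid pure. Then $\ppt(R,(f_1,\ldots,f_r)R) = \lambda(h)$, and $g \notin \n^{m+2}$.
\end{lemma}

\begin{proof}
Let $\overline{B}$ be the $p$-completed quotient of $B$ by all roots of the $g_j$. It is a perfectoid $R$-algebra. Every perfectoid $R$-algebra with roots of the $f_i$ receives a map from $\overline{B}$ after we adjoin roots of $p$ and of the $x_i$ and extend scalars to $\Ob$. Hence purity may be tested in $\overline{B}$.

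Complete the $g_j$ to a system of parameters $g_\bullet, w_\bullet$ of $A$, and let $b$ generate the socle of $A/(g_\bullet,w_\bullet)$. These parameters form a regular sequence on $B$ in any order, and this remains true when the $g_j$ are replaced by roots. Thus $f^u\eta_R=0$ in $H^d_\m(\overline{B})$ if and only if $f^ub \in (g_\bullet^\delta, w_\bullet)B$ for some small $\delta>0$. This is equivalent to $g^{1-\delta}f^ub \in (g_\bullet,w_\bullet)B$, that is, to $g^{1-\delta}f^u\eta_A=0$. The first assertion follows, and so does the fact that $g^s \notin \n B$ for all $s$.

If $g \in \n^{m+2}$, then $g^{1-1/q}$ is integral over $J^{(m+2)(q-1)}$, where $J=(p^{1/q},x_1^{1/q},\ldots,x_m^{1/q})B$. For large $q$, Remark \ref{facts} \eqref{f:BS} gives $g^{1-1/q} \in J^{(m+1)q} \subseteq \n B$, a contradiction.
\end{proof}

\subsection{Alterations}

We keep the notation $k$ and $W$. Let $O$ be the ring of integers of a finite extension of $W[1/p]$. A \dtf{semistable pair} over $O$ consists of a regular integral flat $O$-scheme $Y$ with reduced special fiber, and a strict normal crossings divisor $E \subseteq Y$ containing the special fiber.

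We need alterations of this kind over power series rings. They are obtained by combining de Jong's method with Gabber's partial algebraization \cite[Expos\'e V]{ILO14}.

\begin{proposition}\label{alteration}
Let $R$ be a complete Noetherian local domain of mixed characteristic with residue field $k$. Let $X \to \Spec R$ be a projective alteration, and let $Z \subsetneq X$ be closed. Then there are a projective alteration $Y \to X$ and a divisor $E$ containing the preimage of $Z$, such that $(Y,E)$ is a semistable pair over some $O$, compatibly with the $W$-structures.
\end{proposition}

\begin{proof}
We induce on $m=\dim R-1$. If $m=0$, we normalize. Let $m \geq 1$; we are free to replace $X$ by an alteration. By the Cohen--Gabber theorem \cite[Expos\'e IV, \S 4]{ILO14}, after a finite extension of $R$ we may assume the following: $R$ is normal, $X \to \Spec R$ is birational, and $R$ is finite over a ring $O[[t_1,\ldots,t_m]]$ and \'etale over it at the generic points of $V(p)$.

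The scheme $X$ is the blowup of an ideal $I$. The semilocalization of $R$ at the generic points of $V(p)$ is a principal ideal domain, so after scaling we may assume that $I$ is the unit ideal there. Hence there is a non-unit $b \in I \cap O[[t]]$, nonzero in $k[[t]]$, such that $R$ is \'etale over $O[[t]]$ away from $V(b)$ and $Z$ lies over $V(pb)$. By a change of coordinates and Weierstrass preparation, we may assume that $b$ is a distinguished polynomial in $t_m$ over $R_0=O[[t_1,\ldots,t_{m-1}]]$.

Now $O[[t]]$ is the $b$-adic completion of $R_0[t_m]$. By Elkik's theorem \cite[Th\'eor\`eme 5]{Elk73}, finite $O[[t]]$-algebras that are \'etale away from $V(b)$ descend to the henselization of $R_0[t_m]$ along $b$. So $R$ is the completed local ring, at a closed point, of an integral projective $R_0$-scheme $C$ whose generic fiber is a curve. As $b \in I$, the ideal $I$ comes from an ideal sheaf on $C$. Let $C_1$ be its blowup, and let $Z_1 \subseteq C_1$ be the preimage of the closure of $V(pb)$.

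By \cite[Theorem 2.4]{dJ97} and \cite[Theorem 5.8]{dJ96}, there are projective alterations $Y_0 \to \Spec R_0$ and $C_2 \to C_1$, and a closed set $E_0 \subsetneq Y_0$, with the following properties. The scheme $C_2$ is a split semistable curve over $Y_0$, smooth over $Y_0 \setminus E_0$. The preimage of $Z_1$ lies in the union of the preimage of $E_0$ and finitely many disjoint sections through the smooth locus. By induction, we may assume that $(Y_0,E_0)$ is a semistable pair. By \cite[Proposition 3.6]{dJ96}, we may also assume that $C_2$ is regular. Each node then has a local equation $vw=T$, where $T$ defines a component of $E_0$. Thus, as in the proof of \cite[Theorem 6.5]{dJ96}, the above union makes $C_2$ a semistable pair.

The morphism $\Spec R \to C$ is regular, and $C_1 \times_C \Spec R = X$. We take $Y$ to be a connected component of $C_2 \times_C \Spec R$.
\end{proof}

\section{Finiteness}\label{S:fin}

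In this section, we prove the finiteness theorem on which our main results rest. We use Notation \ref{setup} throughout.

\subsection{Tilted local cohomology}

The tilt $B^\flat$ contains the elements
\[ X_0=(p^{1/p})^\flat, \quad X_i=x_i^\flat, \quad y_i = h_i^\flat, \quad z=y_1\cdots y_\ell, \quad \varpi = X_0^p. \]
It is a perfect algebra over $S=k[[X_0,\ldots,X_m]]$, and $B^\flat/\varpi=B/p$. Set $\cH=H^{m+1}_{(X)}(B^\flat)$. Frobenius induces a bijection $\varphi$ of $\cH$. As $X_0,\ldots,X_m$ is a regular sequence on $B^\flat$, we have
\begin{equation}\label{torsion}
\cH[\varpi] = H^m_{(x)}(B/p) = H^{m+1}_\n(B)[p].
\end{equation}
Here $y^v$ acts as $h^v$ for $v \in \DD^\ell$, and $\eta = 1/(\varpi X_1\cdots X_m)$ corresponds to $\eta_A$. A \dtf{monomial} in $\cH$ is a class $y^\alpha/X^\beta$ with $\alpha \in \NN^\ell$ and $\beta \in \ZZ^{m+1}$. Every monomial is $X_0$ times a monomial.

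\begin{definition}
Regard $\DD^r$ as the first $r$ coordinates of $\DD^\ell$. For $\xi \in \cH$, set
\[ \theta(\xi) = \sup\set{|u| : u \in \DD^r, \ z^s y^u \xi \neq 0 \text{ for all } s}. \]
Let $\cH_{\leq t}$ and $\cH_{<t}$, for $t>0$, be the $B^\flat$-submodules on which $\theta \leq t$ and $\theta<t$, respectively.
\end{definition}

The number $\theta(\xi)$ is finite, since each $y_i$ acts nilpotently on $\xi$. Note that $z$ involves all of the $h_i$, and not only the $g_j$. This will let us absorb small powers of every $y_i$. The next lemma recovers $\lambda$ from $\theta$.

\begin{lemma}\label{link}
For $\emptyset \neq J \subseteq \set{1,\ldots,r}$, let $\theta_J$ be the function attached to the list obtained from $h$ by omitting the $f_i$ with $i \notin J$. For $q=p^e$, consider the monomial $\mu_q = (g^\flat)^{q-1}\varphi^e(\eta)$.
\begin{enumerate}
\item If $\theta_J(\mu_q)>0$, then $\theta_J(\mu_q) \leq q\lambda(h) - \# J$.
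\item If $\lambda(h)>0$, then there is a $J$ such that $\theta_J(\mu_q) = q\lambda(h)-\#J$ for all $q \gg 0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Remark \ref{facts} \eqref{f:andre}, vanishing for a sublist can be tested in $\cH$. For the sublist and $u \in \DD^J$, we have
\[ z^sy^u\mu_q = \varphi^e\Big( (g^\flat)^{1-(1-s)/q} \prod_{i \in J} y_i^{(s+u_i)/q} \, \eta \Big). \]
If this is nonzero for all $s$, then $\lambda(h) \geq (\#J+|u|)/q$, which proves (1). For (2), let $\mathcal{P}$ be the set of all $u$ in the definition of $\lambda(h)$. Choose $u^*$ in its closure with $|u^*|=\lambda(h)$, and let $J$ be the support of $u^*$. Every element of $\DD^J$ that is less than $u^*$ in each coordinate belongs to $\mathcal{P}$. So the displayed class is nonzero whenever $u_i \leq qu_i^*-1$ for all $i \in J$, and (2) follows.
\end{proof}

\begin{lemma}\label{skoda}
Let $\xi \in \cH$ and $a \in \NN$. Then $\theta(z^{p-1}\varphi(\xi))=p\,\theta(\xi)$, and
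\[ \max\set{\theta(y^\alpha\xi) : \alpha \in \NN^r, \ |\alpha|=a} \leq \max\set{\theta(\xi)-a,0}, \]
with equality if $\theta(\xi)-a \geq r$.
\end{lemma}

\begin{proof}
The first claim holds because $z^sy^uz^{p-1}\varphi(\xi) = \varphi(z^{(s+p-1)/p}y^{u/p}\xi)$. The inequality is clear. For equality, note that if $|u|>a+r-1$, then $u \geq \alpha$ for some $\alpha \in \NN^r$ with $|\alpha|=a$.
\end{proof}

\begin{remark}\label{operators}
Let $t>r$ be a rational number with denominator prime to $p$, and fix $q=p^e>1$ with $(q-1)t \in \NN$. We attach to $t$ the finitely many operators
\[ F_\alpha = y^\alpha z^{q-1}\varphi^e, \qquad \alpha \in \NN^r, \quad |\alpha|=(q-1)t. \]
A \dtf{word} is a composite of these. By Lemma \ref{skoda}, $\theta(F_\alpha\xi) \leq \max\set{t+q(\theta(\xi)-t),0}$, and equality holds for some $\alpha$ whenever the right-hand side is at least $r$.
\end{remark}

Let $\Gamma = \ZZ_p(1)^{m+\ell}$ act on the roots of the $x_i$ and $h_i$. Then $G = \Gamma \rtimes \Gal(\Kb/W[1/p](p^{1/p}))$ acts on $B$ and on $\cH$, and preserves $\theta$. By Remark \ref{facts} \eqref{f:perfd}, the action on $B/p$ is discrete. Applying powers of Frobenius, we see that the actions on the rings $B^\flat/\varpi^l$, and hence on $\cH$, are discrete as well.

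\begin{definition}
Let $\cN \subseteq \cH$ be a $G$-stable $B^\flat$-submodule. We write $\Inv(\cN)$ for the $S$-module of $G$-invariant elements of $\cH/\cN$ that are killed by $\varpi$. We call $\xi \in \cH/\cN$ \dtf{semi-invariant} if $\gamma\xi \in (1+\varpi B^\flat)\xi$ for all $\gamma \in G$.
\end{definition}

\begin{remark}\label{semi}
The group $G$ multiplies each $X_i$ and $y_i$ by $\ZZ_p$-powers of $\epsilon=(1,\zeta_p,\zeta_{p^2},\ldots)$, and $\varpi$ divides $\epsilon-1$. So monomials are semi-invariant, and semi-invariance is preserved by the $X_i$, and by any $F_\alpha$ that preserves $\cN$. Since $X_0^2$ divides $\varpi$, a semi-invariant element killed by $X_0^2$ lies in $\Inv(\cN)$. In particular, a monomial that is killed by $X_0$ in $\cH/\cN$ lies in $X_0\Inv(\cN)$.
\end{remark}

\begin{theorem}\label{ThmFin}
Let $t>0$ be a real number.
\begin{enumerate}
\item The $S$-modules $X_0\Inv(\cH_{\leq t})$ and $X_0\Inv(\cH_{<t})$ are Artinian.
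\item For all $t'<t$ close enough to $t$, the kernel of $\Inv(\cH_{\leq t'}) \to \Inv(\cH_{<t})$ is killed by $X_0$.
\end{enumerate}
\end{theorem}

If some $h_i$ is zero, then $z=0$ and $\theta=0$, so there is nothing to prove. We therefore assume in the next two subsections that all $h_i$ are nonzero.

\subsection{Galois cohomology on an alteration}

By Proposition \ref{alteration}, there is a projective alteration $Y \to \Spec A$ and a semistable pair $(Y,E)$ over some $O \subseteq \Ob$, such that $E$ contains the zeros of all $x_i$ and $h_i$. Let $K=O[1/p]$, and fix a uniformizer $\pi$ of $O$ and roots of $\pi$. Let $\operatorname{val}$ be the valuation of $\Kb$ with $\operatorname{val}(\pi)=1$.

Cover $Y$ by finitely many affine open sets $V_i$, each with functions $T_0,\ldots,T_m$ such that:
\begin{enumerate}
\item[(a)] $\pi=T_0\cdots T_{m'}$ for some $m' \leq m$;
\item[(b)] the $T_j$ that are not units cut out the distinct components of $E \cap V_i$;
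\item[(c)] for $Q=O[T_0,\ldots,T_m]/(T_0\cdots T_{m'}-\pi)$, the relative Frobenius of $Q/p \to \mathcal{O}(V_i)/p$ is an isomorphism.
\end{enumerate}
To find such a chart at a closed point, take regular parameters adapted to $E$, and add $1$ to those that do not define components of $E$. The map from $Q$ induces an isomorphism of completed local rings. The relative Frobenius is a map of finite modules, because $\mathcal{O}(V_i)/p$ is $F$-finite, so it is an isomorphism near the point.

For a non-empty set $I$ of indices, write $\bigcap_{i \in I}V_i = \Spec P_I$. Let $\Lambda_I$ be the list consisting of all $x_j$ and $h_j$, and the functions $T_1,\ldots,T_m$ of each chart in $I$. Inside $(K(Y) \otimes_K \Kb)[w^{1/p^\infty} : w \in \Lambda_I]$, let $\widetilde{P}_I$ be the $P_I$-algebra generated by the elements $c\prod_w w^{a_w}$, with $c \in \Kb^\times$ and $a_w \in \ZZ[1/p]$, whose divisor
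\[ \operatorname{val}(c)\dv(\pi)+\sum_w a_w \dv(w) \]
is effective on $\Spec P_I$. From now on, $D$ denotes a divisor supported on $E$ with coefficients in $\DD$. Let $\widetilde{P}_I(D)$ be the $\widetilde{P}_I$-module generated by the elements as above whose divisor is at least $-D$, and set
\[ \cT_I(D) = (\widetilde{P}_I)_\perfd/p \ \otimes_{\widetilde{P}_I} \widetilde{P}_I(D). \]

Let $K'$ be a finite extension of $K(p^{1/p})$, to be chosen below, with ring of integers $O'$. The group $G_I = \ZZ_p(1)^{\Lambda_I} \rtimes \Gal(\Kb/K')$ acts on $\cT_I(D)$, and everything is functorial in $I$ and $D$. Let $C(D)$ be the total \v{C}ech complex of the cochain complexes $C^\bullet(G_I, \mb \otimes_{\Ob} \cT_I(D))$. It is a complex of $A \otimes_W O'$-modules killed by $p$, and we set
\[ M(D) = H^m_{(x)}(C(D)). \]

We first describe these objects in a chart $i \in I$. Set
\[ Q_\infty = Q[T_0^{1/p^\infty},\ldots,T_m^{1/p^\infty}] \otimes_{O[\pi^{1/p^\infty}]} \Ob, \]
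where the roots of $\pi$ are identified with the products of the roots of $T_0,\ldots,T_{m'}$. Let $\Gamma_T=\ZZ_p(1)^m$ act on the roots of $T_1,\ldots,T_m$. Let $b_j$ be the coefficient of $D$ along $T_j=0$, with $b_j=0$ if $T_j$ is a unit on $V_i$.

\begin{lemma}\label{toric}
The ring $(\widetilde{P}_I)_\perfd$ exists, $G_I$ acts discretely on $\cT_I(D)$, and
\[ R\Gamma(G_I, \mb \otimes \cT_I(D)) \simeq R\Gamma\big(\Gamma_T \rtimes \Gal(\Kb/K'), \ \mb \otimes (P_I \otimes_Q T^{-b}Q_\infty)/p\big). \]
Moreover, for each $a$ there is a quasi-coherent sheaf $\mathcal{F}^a(D)$ on $Y$ whose module of sections over $\Spec P_I$ is $H^a(G_I,\mb \otimes \cT_I(D))$.
\end{lemma}

\begin{proof}
The ring $Q_\infty$ is flat over $Q$, and Frobenius $Q_\infty/p^{1/p} \to Q_\infty/p$ is bijective. By (c) and Remark \ref{facts} \eqref{f:ops}, the $p$-completion of $P_\infty = P_I \otimes_Q Q_\infty$ is perfectoid. By (b), each $w \in \Lambda_I$ is a unit $u_w$ of $P_I$ times a monomial in the $T_j$. Therefore
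\[ \widetilde{P}_I = P_\infty[u_w^{1/p^\infty}] \quad \text{and} \quad \widetilde{P}_I(D)=T^{-b}\widetilde{P}_I, \]
where $w$ runs over the entries of $\Lambda_I$ other than the coordinates of the chart $i$. The first two claims now follow from Remark \ref{facts} \eqref{f:perfd}.

The finite layers of $\widetilde{P}_I$ over $P_\infty$ are Galois away from $V(p)$, and the group of the whole tower is the kernel of $G_I \to \Gamma_T \rtimes \Gal(\Kb/K')$. By Remark \ref{facts} \eqref{f:purity}, the cohomology of this kernel on $\cT_I(D)$ is $T^{-b}P_\infty/p$, up to modules killed by $\mb$. Tensoring with the flat module $\mb$ removes the error and gives the displayed formula. The formula shows that the cohomology for $I$ is obtained from that for $\set{i}$ by the flat base change $P_{\set{i}} \to P_I$, which is the last claim.
\end{proof}

Given an integer $\nu$ and an integral divisor $\sigma$, let $M_\sigma$ be the direct limit of the $M(D)$ over the directed set of all $D$ with $\down{p^\nu D} = \sigma$.

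\begin{proposition}\label{galois}
Fix a divisor $D_{\max}$. One can choose $\nu$, $K'$, and a non-unit $\tau \in O'$ with $\tau^4 \mid p^{1/p}$, so that the following hold for all $D \leq D_{\max}$ and $\sigma=\down{p^\nu D}$.
\begin{enumerate}
\item The kernel of $M(D) \to M_\sigma$ is killed by $\tau$.
\item The $A$-module $\tau M_\sigma$ is Artinian.
\end{enumerate}
\end{proposition}

\begin{proof}
Given $\nu \geq 2$, let $\rho$ be whichever of $\pi^{1/p^\nu}$ and $\zeta_{p^\nu}-1$ has the larger valuation. Set $K''=K(p^{1/p},\pi^{1/p^\nu},\zeta_{p^\nu})$, with ring of integers $O''$. We take $K'=K''(\zeta_{p^j})$ for some $j \gg \nu$, and prove both claims for $\tau=\rho^c$, where $c$ depends only on $m$. This suffices, since the valuation of $\rho$ tends to zero as $\nu$ grows.

Call a module $N$ \emph{negligible}, \emph{nearly finite}, or \emph{nearly Artinian} if $\rho^cN$ is zero, finitely generated, or Artinian, respectively. Each property passes to subquotients, and to extensions after adding the exponents. The spectral sequences below begin in degree at least $-1$ and are used only in degrees at most $m$, so $c$ stays bounded in terms of $m$.

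\emph{Step 1: Changing $D$.} The module $T^{-b}Q_\infty$ is spanned by the elements $\kappa T_1^{a_1}\cdots T_m^{a_m}$, with $\kappa \in \Kb$ and $a \in \ZZ[1/p]^m$, such that
\[ \operatorname{val}(\kappa) \geq -b_0, \qquad \operatorname{val}(\kappa)+a_l \geq -b_l \ \ (1 \leq l \leq m'), \qquad a_l \geq -b_l \ \ (l>m'). \]
Grouping by the class $\chi$ of $a$ modulo $\ZZ^m$ gives a decomposition $T^{-b}Q_\infty = \bigoplus_\chi N_\chi(b)$ into flat $Q$-modules, on which $\Gamma_T$ acts by the character $\chi$.

If $p^\nu\chi \neq 0$, then some $\gamma \in \Gamma_T$ acts by a root of unity of order greater than $p^\nu$. As $\Gamma_T$ is abelian, $\gamma$ acts trivially on cohomology. So the $\Gamma_T$-cohomology of the $\chi$-part is killed by $\rho$.

Suppose that $p^\nu\chi=0$, and let $D \leq D'$ satisfy $\down{p^\nu D}=\down{p^\nu D'}$. The conditions for $l>m'$ are then the same for $b$ and $b'$, and the other conditions differ by less than $p^{-\nu}$. So $N_\chi(b')/N_\chi(b)$ is killed by $\rho$.

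By Lemma \ref{toric}, the cone of $C(D) \to C(D')$ thus has negligible cohomology in degrees at most $m$. Hence $M(D) \to M(D')$ has negligible kernel and cokernel, with a uniform exponent, and so does $M(D) \to M_\sigma$. This proves (1). For (2), it remains to show that $M(D)$ is nearly Artinian for each of the finitely many divisors $D=\sigma/p^\nu \leq D_{\max}$.

\emph{Step 2: The group $\Gamma_T$.} Let $D$ be such a divisor, and let $\chi$ be one of the finitely many characters with $p^\nu\chi=0$. The above description shows that $N_\chi(b) = N^0 \otimes_{O''} \Ob$, where $N^0$ is a finite $Q \otimes_O O''$-module. So the $\chi$-part of the $\Gamma_T$-cohomology in degree $a$ is
\[ H^a(\Gamma_T, (P_I \otimes_Q N^0)/p) \otimes_{O''} \mb. \]
The first factor is a finite $P_I$-module on which $\Gal(\Kb/K'')$ acts discretely through the cyclotomic character. We take $j$ so large that $\Gal(\Kb/K')$ acts trivially on all of these modules.

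\emph{Step 3: The group $\Gal(\Kb/K')$.} We claim that, for $j$ large, $H^a(\Gal(\Kb/K'), N \otimes_{O'} \mb)$ is nearly finite for every finite $(P_I \otimes_O O')/p$-module $N$ with trivial action.

Let $(O_\infty,\m_\infty)$ be the ring of integers of $K'(\mu_{p^\infty})$, and set $W_j=W[\zeta_{p^j}]$ and $W_\infty=W[\mu_{p^\infty}]$. By \cite[\S 3.2]{Tat67}, finite extensions of $O_\infty$ are almost \'etale, and the valuation of the different of $O'/W_j$ tends to zero as $j$ grows. We take $j$ so large that this different divides $\rho$, and that $K'(\mu_{p^\infty})/K'$ has group $\Gamma_j=1+p^j\ZZ_p$. The cohomology in question is then $H^a(\Gamma_j,N \otimes_{O'} \m_\infty)$. The inclusions of $\m_\infty$ and of $O' \otimes_{W_j} W_\infty$ in $O_\infty$ have cokernels killed by $\rho$. So multiplication by $\rho^2$ on $N \otimes \m_\infty$ factors equivariantly through
\[ N \otimes_{W_j} W_\infty = \bigoplus_{\zeta \in \mu_{p^\infty}/\mu_{p^j}} N\zeta. \]
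If $\zeta$ has order $p^e$ with $e \geq 2j$, then the stabilizer of $N\zeta$ is $1+p^{e-j}\ZZ_p$, and its generator acts on $N\zeta$ by a primitive $p^j$-th root of unity. By Shapiro's lemma, the orbit of this summand has cohomology killed by $\zeta_{p^j}-1$, and hence by $\rho$. The other summands are finite in number, and have finitely generated cohomology. This proves the claim.

\emph{Step 4: Conclusion.} By Steps 1--3 and Hochschild--Serre, the sheaves $\rho^c\mathcal{F}^a(D)$ are coherent for $a \leq m$. As $Y$ is proper over $A$, the modules $H^l(Y,\mathcal{F}^a(D))$ are nearly finite. They form the second page of a spectral sequence converging to the cohomology of $C(D)$, which is therefore nearly finite in degrees at most $m$. Local cohomology of a finite $k[[x]]$-module is Artinian, so $M(D)$ is nearly Artinian.
\end{proof}

Fix $\nu$, $K'$, and $\tau$ as in Proposition \ref{galois}, and let $G' = \Gamma \rtimes \Gal(\Kb/K') \subseteq G$. Elements of $O'$ act on $\varpi$-torsion $B^\flat$-modules through $B^\flat/\varpi=B/p$. When convenient, we lift $\tau$ to $B^\flat$.

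For $v \in \DD^\ell$, set $D_v=\sum_i v_i\dv(h_i)$, so that $\widetilde{P}_I(D_v) = h^{-v}\widetilde{P}_I$. Let $h^{-v}B$ be the free $B$-module on a symbol $h^{-v}$, with the evident action of $G$. The equivariant maps $B \to (\widetilde{P}_I)_\perfd$ give a map $R\Gamma(G',\mb \otimes h^{-v}B/p) \to C(D_v)$. As $B/p$ has local cohomology only in degree $m$, we obtain from \eqref{torsion} a map
\[ \big(\mb \otimes h^{-v}\cH[\varpi]\big)^{G'} \longrightarrow M(D_v). \]
Suppose that $\xi \in \cH$ satisfies
\begin{equation}\label{admissible}
\varpi y^v\xi=0 \quad \text{and} \quad y^v(\gamma\xi-\xi)=0 \ \text{ for all } \gamma \in G'.
\end{equation}
Then $\tau \otimes h^{-v}(y^v\xi)$ is invariant, and we denote its image by $[\xi]_v \in M(D_v)$. This class depends $A \otimes_W O'$-linearly on $y^v\xi$, and it maps to $[\xi]_{v'}$ whenever $v \leq v'$.

\begin{lemma}\label{detect}
If $[\xi]_v=0$, then $\tau^2z^\delta y^v\xi=0$ for every positive $\delta \in \DD$.
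\end{lemma}

\begin{proof}
Let $\cK$ be $H^m_{(x)}$ of the \v{C}ech complex of the rings $\cT_I(0)$, and let $U$ be the kernel of $H^m_{(x)}(B/p) \to \cK$. It is a $\Gamma$-stable $B$-submodule. Forgetting the group actions gives a map $M(D_v) \to \cK$ that sends $[\xi]_v$ to the image of $\tau y^v\xi$. So it suffices to show that $U$ is killed by all roots of $b=ph_1\cdots h_\ell$.

Choose roots of all the functions in the lists $\Lambda_I$ in an algebraic closure of $K(Y)$ containing $\Kb$, and let $Y^+$ be the normalization of $Y$ in this field. The $p$-completions of the rings $P_I^+$ are perfectoid, so we get a map $\cK \to H^m_{(x)}(R\Gamma(Y^+,\mathcal{O}/p))$. The ring $(A \otimes_W \Ob)[x^{1/p^\infty}]$ is a filtered union of regular rings finite over $A$. By Remark \ref{facts} \eqref{f:dds}, $H^m_{(x)}(A_\infty/p)$ injects into $H^m_{(x)}(R\Gamma(Y^+,\mathcal{O}/p))$, and hence into $\cK$.

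Now $B/p$ is the direct limit of the rings $A_\infty[h^{1/p^j}]_\perfd/p$, and $A_\infty[h^{1/p^j}]$ is Galois over $A_\infty$ away from $V(b)$. We conclude by applying Lemma \ref{descent} to the preimage of $U$ at each finite level, with $M=H^m_{(x)}(A_\infty/p)$ and $P''=B$.
\end{proof}

\subsection{Invariant classes}

\begin{proof}[Proof of Theorem \ref{ThmFin}]
Fix a real number $t_{\max}$ larger than the given $t$. For $u \in \DD^r$, write $v(s,u)=u+(s,\ldots,s) \in \DD^\ell$, so that $y^{v(s,u)}=z^sy^u$. Apply Proposition \ref{galois} to a divisor that bounds all $D_{v(s,u)}$ with $|u|<t_{\max}$. We prove the theorem with $G'$ in place of $G$. This only enlarges the modules $\Inv$, and makes them $O'$-modules.

For fixed $u$, the divisor $\down{p^\nu D_{v(s,u)}}$ is constant for $s$ near $1$, and we call it $\sigma(u)$. For $0<t<t_{\max}$, set
\[ \cU_t = \set{u \in \DD^r : t<|u|<t_{\max}} \quad \text{and} \quad \Sigma_t = \sigma(\cU_t). \]
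The sets $\Sigma_t$ are finite, and they shrink as $t$ grows.

Let $\xi \in \cH$ represent an element of $\Inv(\cH_{\leq t})$, and let $u \in \cU_t$. The orbit of $\xi$ is finite, so \eqref{admissible} holds for $v=v(s,u)$ once $s$ is near $1$. Let $[\xi]_u \in M_{\sigma(u)}$ be the image of $[\xi]_{v(s,u)}$. It depends neither on such $s$ nor on the representative $\xi$.

We claim that $[\xi]_u=[\xi]_{u'}$ whenever $\sigma(u)=\sigma(u')$. This is clear if $u \leq u'$. In general, the fiber of $\sigma$ is defined by finitely many conditions $a<L(u) \leq a+1$, where each $L$ is affine with non-negative coefficients. These conditions hold along the segment from $u$ to $u'$, as does $t<|u|<t_{\max}$. By compactness, they persist when a point of the segment is decreased by less than some fixed $\delta>0$ in each coordinate. We can therefore find points $u=u_0,u_1,\ldots,u_l=u'$ such that all $u_i$, and all coordinatewise minima $\min(u_i,u_{i+1})$, lie in $\cU_t$ and in the same fiber. The claim follows.

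We have thus defined an $A \otimes_W O'$-linear map
\[ \kappa_t \colon \Inv(\cH_{\leq t}) \longrightarrow \bigoplus_{\sigma \in \Sigma_t} M_\sigma. \]
Suppose that $\kappa_t(\xi)=0$. For each $u \in \cU_t$ and $s$ near $1$, Proposition \ref{galois} (1) gives $[\tau\xi]_{v(s,u)}=0$. By Lemma \ref{detect}, $\tau^3z^{s'}y^u\xi=0$ for $s<s'<1$. Hence $\theta(\tau^3\xi) \leq t$, and so $\tau^3$ kills the kernel of $\kappa_t$. It follows that $\tau^4\Inv(\cH_{\leq t})$ is a quotient of $\tau \cdot \operatorname{im}(\kappa_t)$, which is Artinian over $A/p=k[[X_1,\ldots,X_m]]$ by Proposition \ref{galois} (2). As $X_0$ acts as $p^{1/p} \in \tau^4O'$, the module $X_0\Inv(\cH_{\leq t})$ is Artinian.

Finally, $\Sigma_{t'}$ is constant for $t'<t$ near $t$, and the maps $\kappa_{t'}$ are then compatible. By the finiteness of orbits, $\Inv(\cH_{<t})$ is the direct limit of the modules $\Inv(\cH_{\leq t'})$. So the $\kappa_{t'}$ factor through a single map defined on $\Inv(\cH_{<t})$, whose kernel is again killed by $\tau^3$. As before, $X_0\Inv(\cH_{<t})$ is Artinian. The kernel in (2) lies in the kernel of $\kappa_{t'}$, so it is killed by $X_0$.
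\end{proof}

\subsection{Values on monomials}

To handle limits of thresholds, we need to know that $\lambda$ takes rational values on all lists of power series. Given Theorem \ref{ThmFin}, this follows the pattern of the arguments for $F$-jumping numbers in \cite{BMS09, KLZ09}.

\begin{remark}\label{HSL}
We use the following form of the Hartshorne--Speiser--Lyubeznik theorem, which is Matlis dual to \cite[Proposition 2.13]{Bli13}. Consider finitely many $q$-linear operators on an Artinian $S$-module. If each element is killed by all sufficiently long words in these operators, then all words of some fixed length are zero.
\end{remark}

\begin{proposition}\label{rational}
If $\mu$ is a monomial with $\theta(\mu)>r$, then $\theta(\mu) \in \QQ$. Consequently, $\lambda(h) \in \QQ$.
\end{proposition}

\begin{proof}
Let $\Theta$ be the set of values of $\theta$ on monomials that lie in $(r,r+1]$. We identify this interval with $\RR/\ZZ$. By Lemma \ref{skoda}, $\Theta$ contains the class of every $\theta(\mu)>r$, and is stable under multiplication by $p$. So it suffices to show that $\Theta$ is finite. The last assertion then follows from Lemma \ref{link} (2).

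Suppose first that a sequence in $\Theta$ strictly decreases to $t$. Multiply each corresponding monomial by the largest power of $X_0$ that keeps $\theta>t$. By Remark \ref{semi}, we obtain nonzero elements of $X_0\Inv(\cH_{\leq t})$ on which $\theta$ tends to $t$. As $t'$ decreases to $t$, the submodules of $X_0\Inv(\cH_{\leq t})$ cut out by $\theta \leq t'$ are therefore nonzero, but have zero intersection. This contradicts Theorem \ref{ThmFin} (1). Hence $\Theta$ is well ordered.

Next, let $t \in (r,r+1]$ be rational with denominator prime to $p$. We show that $\Theta$ does not accumulate at $t$ from below. Choose $t' \in (r,t)$ as in Theorem \ref{ThmFin} (2), and let $N \subseteq \cH/\cH_{\leq t'}$ be the $S$-module generated by the monomials with $\theta<t$. Each of these is killed by $X_0$. Otherwise, some multiple by a power of $X_0$ would be killed by $X_0^2$ but not by $X_0$; it would lie in $\Inv(\cH_{\leq t'})$ and contradict the choice of $t'$. So $N \subseteq X_0\Inv(\cH_{\leq t'})$, and $N$ is Artinian. By Remark \ref{operators}, the operators attached to $t$ act on $N$, and each element is killed by all long words. By Remark \ref{HSL}, all words of some length $l$ kill $N$. If a monomial had $\theta=t-\delta$ with $0<q^l\delta<t-t'$, then some word of length $l$ would take it to a class with $\theta=t-q^l\delta>t'$. This is impossible.

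If $\Theta$ were infinite, its accumulation points in $\RR/\ZZ$ would form a non-empty compact set stable under multiplication by $p$. As $\Theta$ is well ordered, this set would be countable, and each of its points would be a limit from below. A minimal non-empty closed stable subset has an isolated point, which is periodic by minimality. A periodic point is rational with denominator prime to $p$, and this contradicts the previous paragraph.
\end{proof}

\section{The ascending chain condition and $\m$-adic determinacy}\label{S:main}

In this section, we let the list $h$ vary and prove Theorems \ref{ThmACC} and \ref{ThmDet}.

\subsection{A model before perfection}

Fix $m$, $\ell$, and $r$. Each $h_i \in \n$ has a unique expansion
\[ h_i = \sum_{0 \neq \alpha \in \NN^{m+1}} [c_{i\alpha}]\, p^{\alpha_0}x_1^{\alpha_1}\cdots x_m^{\alpha_m}, \qquad c_{i\alpha} \in k, \]
and $h_i$ modulo $\n^N$ determines the $c_{i\alpha}$ with $|\alpha|<N$. Thus lists over $k$ are the $k$-points of
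\[ \sX=\Spec \cR, \qquad \cR=\FF_p[C_{i\alpha} : 1 \leq i \leq \ell, \ 0 \neq \alpha \in \NN^{m+1}]. \]
A subset of $\sX$ is \dtf{constructible} if it is a finite Boolean combination of hypersurfaces. These sets generate the constructible topology, in which $\sX$ is compact.

Give $\mathfrak{S}=W[[X_0,\ldots,X_m]]$ the $\delta$-structure with $\delta(X_i)=0$, and set $\mathsf{d}=p-X_0^p$. Then $(\mathfrak{S},\mathsf{d})$ is a bounded prism with $\mathfrak{S}/\mathsf{d}=A[p^{1/p}]$. Let $\tilde{h}_i \in \mathfrak{S}$ be obtained from the above expansion by replacing $p$ with $X_0^p$ and $x_j$ with $X_j$. With $\delta(y_i)=0$, form the prismatic envelope
\[ \Delta = \mathfrak{S}[y_1,\ldots,y_\ell]\Big\{\frac{y_1-\tilde{h}_1}{\mathsf{d}},\ldots,\frac{y_\ell-\tilde{h}_\ell}{\mathsf{d}}\Big\}^{\wedge}. \]
By \cite[Proposition 3.13]{BS22}, such an envelope is $(p,\mathsf{d})$-completely flat over the base prism, and its formation commutes with base change of bounded prisms. Set
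\[ \bH_h = H^{m+1}_{(X)}(\Delta/p). \]
The $X_i$, the $y_i$, and $\varphi$ act on $\bH_h$, so monomials and the operators $F_\alpha$ make sense there.

\begin{lemma}\label{model}
\
\begin{enumerate}
\item There is a map $\bH_h \to \cH$, compatible with monomials and with these operators, whose kernel consists of the elements killed by a power of $\varphi$.
\item There is a free $\cR$-module $\bH$, with monomials, linear operators $X_i$ and $y_i$, and a $p$-linear operator $\varphi$, such that $\bH_h = \bH \otimes_{\cR} k$ for every $k$ and every $h \in \sX(k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Perfect prisms over $\mathfrak{S}$ correspond to perfectoid $A$-algebras $P$ with roots of $p$ and of the $x_i$ \cite[Theorem 3.10]{BS22}. A $\delta$-map $\Delta \to W(P^\flat)$ over $\mathfrak{S}$ sends each $y_i$ to a Teichm\"uller element congruent to $\tilde{h}_i$ modulo $\mathsf{d}$, so it amounts to a choice of roots of the $h_i$ in $P$. Hence the completed perfection of $\Delta/p$ is the tilt of $B_0=A[p^{1/p^\infty},x^{1/p^\infty},h^{1/p^\infty}]_\perfd$, and $\varinjlim_\varphi \bH_h = H^{m+1}_{(X)}(B_0^\flat)$. The ring $B$ is obtained from $B_0$ by extending scalars to $\Ob$. By faithful flatness, $H^{m+1}_{(X)}(B_0^\flat) \to \cH$ is injective on $\varpi$-torsion, and hence injective. This proves (1).

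For (2), form the same envelope over the $p$-completion of $\ZZ_p[C][X]/(X_0^N,\ldots,X_m^N)$, with $\delta(C_{i\alpha})=0$ and with $C_{i\alpha}$ in place of $[c_{i\alpha}]$. Let $\Delta_N$ be its reduction modulo $p$. It is flat over $\cR[X]/(X_0^N,\ldots,X_m^N)$, and base change gives $\Delta_N \otimes_{\cR} k = \Delta/(p,X_0^N,\ldots,X_m^N)$. For $N=1$, all $\tilde{h}_i$ vanish, so $\Delta_1$ is a base change from $\FF_p$ and is free over $\cR$. Lift a basis compatibly to all $\Delta_N$. As the $X_i$ are nilpotent, flatness shows that the lift is a basis of $\Delta_N$ over $\cR[X]/(X_0^N,\ldots,X_m^N)$. Thus the direct limit $\bH$ of the $\Delta_N$, under multiplication by $X_0\cdots X_m$, is free over $\cR$ and has the required properties.
\end{proof}

\subsection{Certificates}

Fix a rational number $t>r$ with denominator prime to $p$, the operators $F_\alpha$ attached to $t$, and a monomial $\mu$.

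\begin{definition}
A \dtf{certificate} for $(\mu,t)$ at $h$ is a pair $V' \subseteq V$ of finite-dimensional $k$-subspaces of $\bH_h$ such that:
\begin{enumerate}
\item $X^\beta\mu \in V \setminus V'$ for some $\beta \in \NN^{m+1}$;
\item for every $\xi \in V \setminus V'$, there are $\alpha$ and $\beta$ with $X^\beta F_\alpha\xi \in V \setminus V'$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{certificate}
We have $\theta(\mu) \geq t$ if and only if there is a certificate for $(\mu,t)$ at $h$. In particular, the lists with $\theta(\mu) \geq t$ are the points of a union of constructible subsets of $\sX$.
\end{proposition}

\begin{proof}
Let $\bH_{\mathrm{nil}} \subseteq \bH_h$ be the preimage of $\cH_{<t}$. We first check that each $\xi \in \bH_{\mathrm{nil}}$ is killed by all long words. Choose $t'$ with $\theta(\xi)<t'<t$. There is a finite set of vectors of degree greater than $\theta(\xi)$ such that every $u$ with $|u| \geq t'$ dominates one of them. So a single $s$ gives $z^sy^u\xi=0$ in $\cH$ for all such $u$. In $\cH$, a word of length $l$ sends $\xi$ to
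\[ \varphi^{el}(z^{1-q^{-l}}y^u\xi), \qquad \text{with } |u|=t(1-q^{-l}), \]
which is zero for large $l$. There are finitely many words of length $l$, so by Lemma \ref{model} (1), all sufficiently longer words kill $\xi$ in $\bH_h$.

If there is a certificate, then for every $l$ there is a word $F$ of length $l$ such that some multiple of $F\mu$ lies in $V \setminus V'$. Thus $F\mu \neq 0$, so $\mu \notin \bH_{\mathrm{nil}}$.

Conversely, suppose that $\theta(\mu) \geq t$. Let $\overline{V} \subseteq \cH/\cH_{<t}$ be the space of elements that come from $\bH_h$, lie in $X_0\Inv(\cH_{<t})$, and are killed by all $X_i$. It is finite-dimensional by Theorem \ref{ThmFin} (1). Every nonzero element of $\cH/\cH_{<t}$ has a nonzero multiple by some $X^\beta$ that is killed by all $X_i$. By Remark \ref{semi}, some $X^{\beta_0}\mu$ therefore has nonzero image in $\overline{V}$.

Let $\xi = X_0\xi'$ be a nonzero element of $\overline{V}$, with $\xi' \in \Inv(\cH_{<t})$. By Remark \ref{operators}, $F_\alpha\xi \neq 0$ for some $\alpha$. Choose $\beta$ so that
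\[ X^\beta F_\alpha\xi = X_0 \cdot \big(X^\beta X_0^{q-1}F_\alpha\xi'\big) \]
is nonzero and killed by all $X_i$. The element in parentheses is semi-invariant and killed by $X_0^2$. By Remark \ref{semi}, $X^\beta F_\alpha\xi$ is a nonzero element of $\overline{V}$.

It remains to lift this to $\bH_h$. Let $V_1$ be the $S$-module generated by $X^{\beta_0}\mu$ and by lifts of a basis of $\overline{V}$. It has finite length, and its image is $\overline{V}$. Set $V_2 = V_1+\sum_\alpha S \cdot F_\alpha V_1$. Let $V'$ be the $S$-module generated by $V_2 \cap \bH_{\mathrm{nil}}$ and its images under all words. By the first paragraph, $V'$ is a submodule of $\bH_{\mathrm{nil}}$ of finite length. Set $V=V_1+V'$. Since $(V_2+V') \cap \bH_{\mathrm{nil}} = V'$, an element of $V_2+V'$ lies in $V \setminus V'$ exactly when its image is a nonzero element of $\overline{V}$. As $X^\beta F_\alpha V \subseteq V_2+V'$, the previous paragraph shows that $V' \subseteq V$ is a certificate.

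For the last assertion, fix a basis of $\bH$. Any certificate lies in the span of a finite subset of this basis. Given such a subset, the $X^\beta F_\alpha$ are zero on its span for all but finitely many $\beta$, and are otherwise given by finite matrices over $\cR$. So the existence of a certificate in this span is a first-order condition on finitely many $c_{i\alpha}$. By quantifier elimination for algebraically closed fields, it defines a constructible set.
\end{proof}

\begin{proposition}\label{constructible}
Let $c>0$ be rational. The lists with $\lambda(h)<c$ are the points of a closed subset of $\sX$ defined by finitely many equations. Moreover, there is an $\varepsilon>0$ such that $\lambda$ takes no value in $(c-\varepsilon,c)$.
\end{proposition}

\begin{proof}
By Lemma \ref{link}, $\lambda(h) \geq c$ if and only if $\theta_J(\mu_q) \geq qc-\#J$ for some $J$ and some $q$ such that $qc>2r$ and $qc$ has denominator prime to $p$. By Proposition \ref{certificate}, applied to the sublists, this locus is a union of constructible sets.

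For $q$ a power of $p$ and $a \in \NN$, let $Z(q,a) \subseteq \sX$ be the locus where $y^\alpha\mu_q=0$ in $\bH_h$ for all $\alpha \in \NN^r$ with $|\alpha|=a$. By Lemma \ref{model} (2), it is closed and defined by finitely many equations. Every $u$ with $|u| \geq (a+r)/q$ dominates some such $\alpha/q$, so $\lambda \leq (a+r)/q$ on $Z(q,a)$.

Suppose that $\lambda(h)<c$. Choose $q_0$ and $a_0$ with $\lambda(h)<a_0/q_0$ and $(a_0+2r)/q_0<c$. There is an $s$ such that $(g^\flat)^sy^{\alpha/q_0}\eta=0$ in $\cH$ for the finitely many $\alpha \in \NN^r$ with $|\alpha|=a_0$. By Lemma \ref{model} (1), for $q \gg q_0$ we have $y^{q\alpha/q_0}\mu_q=0$ in $\bH_h$ for all of these $\alpha$. Hence $h \in Z(q,a)$ for $a=(a_0+r)q/q_0$, and $(a+r)/q<c$.

So the locus $\lambda<c$ is the union of the sets $Z(q,a)$ with $(a+r)/q<c$. These sets are open in the constructible topology. By the first paragraph, the locus is also closed in that topology, and hence compact. It is therefore covered by finitely many of the $Z(q,a)$, and both assertions follow.
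\end{proof}

\subsection{Main results}

\begin{remark}\label{presentation}
Let $(R,\fa) \in \mathscr{C}_{n,p}$, and set $d=\dim R$. By Lemma \ref{residue}, we may assume that $R=A/I$, with $A$ as in Notation \ref{setup} and $m$ the embedding dimension of $R$. The ideal $I$ is generated by a regular sequence of length $m+1-d$, and all but one of the generators may be chosen in $\n^2$. Lemma \ref{adjunction} gives $2(m+1-d)-1 \leq m+1$, so $m \leq 2n$. The same lemma shows that no minimal generator of $I$ lies in $\n^{2n+2}$.

As $k$ is infinite, $\fa$ is integral over a subideal generated by $n$ elements. By Remark \ref{generators} and Lemma \ref{adjunction}, $\ppt(R,\fa)=\lambda(h)$ for a list $h$ with $r=n$, $m \leq 2n$, and $\ell \leq 3n+1$.
\end{remark}

\begin{theorem}\label{ThmACC}
The set $\set{\ppt(R,\fa) : (R,\fa) \in \mathscr{C}_{n,p}}$ satisfies the ACC, and its closure in $\RR$ is contained in $\QQ$. In particular, the plus-pure thresholds in all complete regular local rings of dimension at most $n$ and mixed characteristic $(0,p)$ satisfy the ACC.
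\end{theorem}

\begin{proof}
By Remark \ref{presentation}, it suffices to treat the set of values of $\lambda$ for fixed $m$, $\ell$, and $r$. By Proposition \ref{constructible}, $\lambda(h)$ depends only on the image of $h$ in $\sX$, and the function $\lambda \colon \sX \to \RR$ is continuous for the constructible topology. Its image is therefore compact, and it lies in $\QQ$ by Proposition \ref{rational}. A strictly increasing sequence of values would thus converge to a rational number $c>0$, contradicting the gap in Proposition \ref{constructible}. The last assertion follows from Proposition \ref{plus}.
\end{proof}

\begin{theorem}\label{ThmDet}
For every rational $c>0$, there is an integer $N=N(n,p,c)$ with the following property. Let $(R,\fa)$ and $(R',\fa')$ belong to $\mathscr{C}_{n,p}$, and suppose that some ring isomorphism $R/\m^N \cong R'/(\m')^N$ carries the image of $\fa$ onto the image of $\fa'$. Then
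\[ \ppt(R,\fa) \geq c \quad \text{if and only if} \quad \ppt(R',\fa') \geq c. \]
\end{theorem}

\begin{proof}
By Proposition \ref{constructible}, we may choose $N \geq 2n+2$ so that, for all $m$, $\ell$, and $r$ as in Remark \ref{presentation}, the condition $\lambda(h) \geq c$ depends only on $h$ modulo $\n^N$.

Choose a surjection $C[[x_1,\ldots,x_m]] \to R$, where $C$ is a Cohen ring and $m$ is the embedding dimension. By formal smoothness of $C$, the induced map to $R'/(\m')^N$ lifts to a surjection onto $R'$. Applying Lemma \ref{residue} to both rings, we may assume that $R=A/I$ and $R'=A/I'$, where $I+\n^N=I'+\n^N$. By Remark \ref{presentation}, no minimal generator of $I$ or $I'$ lies in $\n^N$. Hence
\[ I/\n I \cong (I+\n^N)/(\n I+\n^N) = (I'+\n^N)/(\n I'+\n^N) \cong I'/\n I'. \]
So $I$ and $I'$ have minimal generators $g_j$ and $g_j'$ with $g_j \equiv g_j' \bmod \n^N$.

Suppose that $\ppt(R,\fa) \geq c$. Choose $f_1,\ldots,f_n \in \n$ lifting generators of a reduction of $\fa$, and choose $f_i' \equiv f_i \bmod \n^N$ lifting elements of $\fa'$. By Lemma \ref{adjunction}, $\lambda(f,g) \geq c$. By the choice of $N$, we have $\lambda(f',g') \geq c$, and so $\ppt(R',\fa') \geq c$. The converse follows by symmetry.
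\end{proof}

\begin{corollary}\label{CorSC}
If $(R,fR) \in \mathscr{C}_{n,p}$, then there is an integer $N$, depending only on $n$, $p$, and $\ppt(R,f)$, such that $\ppt(R,f+h) \geq \ppt(R,f)$ for every $h \in \m^N$.
\end{corollary}

\begin{proof}
The number $c=\ppt(R,f)$ is rational by Theorem \ref{ThmACC}. If $c=0$, there is nothing to prove, and otherwise Theorem \ref{ThmDet} applies.
\end{proof}

\begin{corollary}\label{CorRam}
Let $c>0$ be rational, and let $N=N(n,p,c)$. Let $(R,\m,\kappa)$ be a complete regular local ring of dimension $n$ with $p \in \m^N$, and fix an isomorphism $R/\m^N \cong \kappa[[t_1,\ldots,t_n]]/(t)^N$. If $f \in \m$ and $f_0 \in \kappa[[t_1,\ldots,t_n]]$ have corresponding images, then $\ppt(R,f) \geq c$ if and only if $\fpt(f_0) \geq c$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{ThmDet} with $R'=\kappa[[t_1,\ldots,t_n]]$.
\end{proof}

\begin{thebibliography}{MMRS25}

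\bibitem[And18]{And18}
Y.~Andr\'e, \emph{La conjecture du facteur direct}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{127} (2018), 71--93.

\bibitem[BJP+25]{BJP25}
M.~Benozzo, V.~Jagathese, V.~Pandey, P.~Ram\'irez-Moreno, K.~Schwede, and P.~Sridhar, \emph{Bounds on the plus-pure thresholds of some hypersurfaces in (ramified) regular rings}, preprint, 2025.

\bibitem[Bha18]{Bha18}
B.~Bhatt, \emph{On the direct summand conjecture and its derived variant}, Invent. Math. \textbf{212} (2018), 297--317.

\bibitem[Bha20]{Bha20}
B.~Bhatt, \emph{Cohen--Macaulayness of absolute integral closures}, arXiv:2008.08070.

\bibitem[BMP+24]{BMP24}
B.~Bhatt, L.~Ma, Z.~Patakfalvi, K.~Schwede, K.~Tucker, J.~Waldron, and J.~Witaszek, \emph{Perfectoid pure singularities}, preprint, 2024.

\bibitem[BMS18]{BMS18}
B.~Bhatt, M.~Morrow, and P.~Scholze, \emph{Integral $p$-adic Hodge theory}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{128} (2018), 219--397.

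\bibitem[BS22]{BS22}
B.~Bhatt and P.~Scholze, \emph{Prisms and prismatic cohomology}, Ann. of Math. (2) \textbf{196} (2022), 1135--1275.

\bibitem[Bli13]{Bli13}
M.~Blickle, \emph{Test ideals via algebras of $p^{-e}$-linear maps}, J. Algebraic Geom. \textbf{22} (2013), 49--83.

\bibitem[BMS09]{BMS09}
M.~Blickle, M.~Musta\c{t}\u{a}, and K.~E. Smith, \emph{$F$-thresholds of hypersurfaces}, Trans. Amer. Math. Soc. \textbf{361} (2009), 6549--6565.

\bibitem[CFM+26]{CFM26}
H.~Cai, A.~Fayolle, L.~Ma, K.~Schwede, I.~Smirnov, K.~Tucker, and J.~Waldron, \emph{Perfectoid pure and signature pairs}, arXiv:2610.22059.

\bibitem[CPQ+25]{CPQST}
H.~Cai, S.~Pande, E.~Quinlan-Gallego, K.~Schwede, and K.~Tucker, \emph{Plus-pure thresholds of some cusp-like singularities in mixed characteristic}, arXiv:2501.07528.

\bibitem[\v{C}es19]{Ces19}
K.~\v{C}esnavi\v{c}ius, \emph{Purity for the Brauer group}, Duke Math. J. \textbf{168} (2019), 1461--1486.

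\bibitem[\v{C}S24]{CS24}
K.~\v{C}esnavi\v{c}ius and P.~Scholze, \emph{Purity for flat cohomology}, Ann. of Math. (2) \textbf{199} (2024), 51--180.

\bibitem[dFEM10]{dFEM10}
T.~de~Fernex, L.~Ein, and M.~Musta\c{t}\u{a}, \emph{Shokurov's ACC conjecture for log canonical thresholds on smooth varieties}, Duke Math. J. \textbf{152} (2010), 93--114.

\bibitem[dJ96]{dJ96}
A.~J. de~Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{83} (1996), 51--93.

\bibitem[dJ97]{dJ97}
A.~J. de~Jong, \emph{Families of curves and alterations}, Ann. Inst. Fourier \textbf{47} (1997), 599--621.

\bibitem[Elk73]{Elk73}
R.~Elkik, \emph{Solutions d'\'equations \`a coefficients dans un anneau hens\'elien}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{6} (1973), 553--603.

\bibitem[Fal88]{Fal88}
G.~Faltings, \emph{$p$-adic Hodge theory}, J. Amer. Math. Soc. \textbf{1} (1988), 255--299.

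\bibitem[HMX14]{HMX14}
C.~D. Hacon, J.~McKernan, and C.~Xu, \emph{ACC for log canonical thresholds}, Ann. of Math. (2) \textbf{180} (2014), 523--571.

\bibitem[HNW18]{HNW18}
D.~J. Hern\'andez, L.~N\'u\~nez-Betancourt, and E.~E. Witt, \emph{Local $\m$-adic constancy of $F$-pure thresholds and test ideals}, Math. Proc. Cambridge Philos. Soc. \textbf{164} (2018), 285--295.

\bibitem[ILO14]{ILO14}
L.~Illusie, Y.~Laszlo, and F.~Orgogozo (eds.), \emph{Travaux de Gabber sur l'uniformisation locale et la cohomologie \'etale des sch\'emas quasi-excellents}, Ast\'erisque \textbf{363--364} (2014).

\bibitem[KLZ09]{KLZ09}
M.~Katzman, G.~Lyubeznik, and W.~Zhang, \emph{On the discreteness and rationality of $F$-jumping coefficients}, J. Algebra \textbf{322} (2009), 3238--3247.

\bibitem[MMRS25]{MMRS25}
L.~Ma, P.~M. McDonald, R.~R.G., and K.~Schwede, \emph{The Brian\c{c}on--Skoda theorem for pseudo-rational and Du Bois singularities and uniformity in excellent rings}, preprint, 2025.

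\bibitem[Sat19]{Sat19}
K.~Sato, \emph{Ascending chain condition for $F$-pure thresholds on a fixed strongly $F$-regular germ}, Compos. Math. \textbf{155} (2019), 1194--1223.

\bibitem[Sat21]{Sat21}
K.~Sato, \emph{Ascending chain condition for $F$-pure thresholds with fixed embedding dimension}, Int. Math. Res. Not. IMRN (2021); arXiv:1805.07066.

\bibitem[Sch13]{Sch13}
P.~Scholze, \emph{$p$-adic Hodge theory for rigid-analytic varieties}, Forum Math. Pi \textbf{1} (2013), e1.

\bibitem[TW04]{TW04}
S.~Takagi and K.-i. Watanabe, \emph{On F-pure thresholds}, J. Algebra \textbf{282} (2004), 278--297.

\bibitem[TY26]{TY26}
T.~Takamatsu and S.~Yoshikawa, \emph{Perfectoid pure thresholds of lifts of rational double points}, arXiv:2603.24926.

\bibitem[Tat67]{Tat67}
J.~Tate, \emph{$p$-divisible groups}, Proceedings of a Conference on Local Fields (Driebergen, 1966), Springer, 1967, pp.~158--183.

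\bibitem[Yos25a]{Yos25a}
S.~Yoshikawa, \emph{Computation method for perfectoid purity and perfectoid BCM-regularity}, preprint, 2025.

\bibitem[Yos25b]{Yos25b}
S.~Yoshikawa, \emph{A criterion for perfectoid purity and the rationality of thresholds}, preprint, 2025.

\end{thebibliography}

\end{document}
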